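\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Sums of reciprocals]{Paucity for sums of reciprocals and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A solution of $1/x_1+\cdots+1/x_r=1/y_1+\cdots+1/y_r$ in positive integers up to $N$ is called irreducible if no $x_i$ equals any $y_j$. Konyagin and Korolev saved a small power of $N$ over the bound $N^{r+o(1)}$ for the number of such solutions. We reduce the exponent to $2r/3$. When $3\mid r$ this is the true exponent, and we obtain an asymptotic formula.

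The main step is to show that for $n\ge4$ the equation $1/x_1+\cdots+1/x_n=0$ has $O(N^{n/3-\delta_n})$ solutions of height at most $N$ without a vanishing subsum, where $\delta_n>0$. The proof turns the count into a problem about ordering the vertices of a weighted hypergraph.

Applications include the optimal exponent in the error term for the higher additive energies of reciprocals, an asymptotic formula for any odd number of variables, and a bound for the number of representations of a residue as a sum of modular inverses.
\end{abstract}

\keywords{unit fractions, paucity, additive energy, short Kloosterman sums, vertex orderings}
\subjclass[2020]{11D45, 11D68, 11L05, 05C65}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and overview}
For integers $r\ge 2$ and $N\ge2$, let $J_r(N)$ be the number of solutions to
\begin{equation}\label{eq:sym}
\frac1{x_1}+\cdots+\frac1{x_r}=\frac1{y_1}+\cdots+\frac1{y_r},
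\qquad 1\le x_i,y_i\le N.
\end{equation}
This is the $r$-th \emph{additive energy} of the set $\{1,1/2,\ldots,1/N\}$. The bound $J_r(N)\le N^{r+o(1)}$ is due to Karatsuba~\cite{Kar}. It underlies his estimates for very short Kloosterman sums, as well as later work of Bourgain and Garaev~\cite{BG}. A version for general fractions is the main tool of Bloom and Maynard~\cite{BM} in their work on sets without square differences.

Karatsuba's bound has the same size as the contribution of the diagonal solutions, so it does not reveal how many other solutions there are. This \emph{paucity problem} was taken up by Konyagin and Korolev~\cite{KK1,KK2}. A solution to~\eqref{eq:sym} is \emph{irreducible} if $x_i\ne y_j$ for all $i,j$, and we write $I_r(N)$ for the number of irreducible solutions. Konyagin and Korolev obtained estimates of the shape
\begin{equation}\label{eq:KK}
I_r(N)\le N^{r-\eta_r+o(1)},\qquad J_r(N)=r!N^r+O\left(N^{r-\eta_r+o(1)}\right),
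\end{equation}
with a saving $0<\eta_r<1$, and with explicit dependence on $r$.

After a change of signs, \eqref{eq:sym} becomes a special case of
\begin{equation}\label{eq:main}
\frac1{x_1}+\cdots+\frac1{x_n}=0,\qquad 1\le |x_i|\le N.
\end{equation}
Let $T_n(N)$ be the number of integer solutions to~\eqref{eq:main}. A solution is \emph{non-degenerate} if no non-empty proper subsum vanishes, and $U_n(N)$ denotes the number of these. For $n=4$, equation~\eqref{eq:main} defines Cayley's cubic surface, and a theorem of Heath-Brown~\cite{HB} gives $U_4(N)= N^{1+o(1)}$. For odd $n$, work of Bloom and Kuperberg~\cite{BK} on sums of fractions gives $T_n(N)\le N^{(n-1)/2+o(1)}$.

To our knowledge, all earlier bounds for $U_n(N)$, and for $I_r(N)$ with $n=2r$, have exponent $n/2-O(1)$. Here we lower the exponent to $n/3$. For irreducible solutions the constant $1/3$ is optimal.

\subsection{Non-degenerate and irreducible solutions}
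We begin with the bound on which our asymptotic formulas rest.

\begin{theorem}\label{thm:U}
For every $n\ge4$ there is $\delta_n>0$ such that
$$
U_n(N)\ll N^{n/3-\delta_n}.
$$
\end{theorem}

\begin{remark}
Equation~\eqref{eq:main} defines a hypersurface of degree $n-1$ in $n$ variables, so one may expect that $U_n(N)=N^{1+o(1)}$ for every $n\ge2$. We do not prove this. The limit of our method is described in Remark~\ref{rem:limit}.
\end{remark}

Although Theorem~\ref{thm:U} is presumably not sharp, it suffices to count the irreducible solutions asymptotically whenever $3\mid r$.

\begin{theorem}\label{thm:I}
For every $k\ge1$ we have
$$
I_{3k}(N)=\left(\frac{(3k)!}{2^k\,k!}\right)^2
\left(\frac{6\log 2}{\pi^2}N\log N\right)^{2k}
\left(1+O\left(\frac1{\log N}\right)\right).
$$
If $r\ge2$ is not divisible by $3$, then for some $\delta>0$ depending only on $r$ and all large $N$,
$$
N^{\lfloor 2r/3\rfloor}\ll I_r(N)\ll N^{2r/3-\delta}.
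$$
\end{theorem}

Thus the bounded saving $\eta_r$ in the first estimate of~\eqref{eq:KK} is replaced by $r/3$. When $3\nmid r$, the exact exponent remains undetermined, but it is confined to an interval of length less than $2/3$.

\subsection{Additive energies of reciprocals}
Our next result counts all solutions.

\begin{theorem}\label{thm:J}
For every $r\ge2$ and all large $N$,
$$
N^{r-1}\log N\ll J_r(N)-r!N^r\ll N^{r-1}(\log N)^7.
$$
For every $r\ge1$,
$$
T_{2r+1}(N)=\frac{6\log2}{\pi^2}\,\frac{(2r+1)!}{(r-1)!}\,N^r\log N+O(N^r).
$$
\end{theorem}

The first part gives the optimal exponent in the second estimate of~\eqref{eq:KK} for every $r$. The second part replaces the upper bound that follows from~\cite{BK} by an asymptotic formula.

For a prime $q$, let $\overline x$ denote the inverse of $x$ modulo $q$, and put $\mathbf e_q(z)=\exp(2\pi iz/q)$. Theorem~\ref{thm:J} translates into a formula for the moments of short Kloosterman sums.

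\begin{corollary}\label{cor:Kloost}
If $r\ge2$ and $q\ge rN^{2r-1}$ is prime, then
$$
\frac1q\sum_{a=1}^{q}\left|\sum_{x=1}^N\mathbf e_q(a\overline x)\right|^{2r}
=r!N^r+O\left(N^{r-1}(\log N)^7\right).
$$
\end{corollary}

\subsection{Inhomogeneous equations and congruences}
The exponent $n/3$ also holds for an arbitrary right-hand side.

\begin{theorem}\label{thm:inhom}
Let $n\ge2$. Uniformly in $\lambda\in\Q$, the equation
\begin{equation}\label{eq:inhom}
\frac1{x_1}+\cdots+\frac1{x_n}=\lambda,\qquad 1\le|x_i|\le N,
\end{equation}
has at most $N^{n/3+o(1)}$ integer solutions with $x_i+x_j\ne0$ for all $i\ne j$.
\end{theorem}

Together with the geometry of numbers, this yields the following bound.

\begin{corollary}\label{cor:cong}
Let $n\ge2$ and let $q>N$ be prime. Uniformly in $a\in\Z$, the congruence
$$
\overline{x}_1+\cdots+\overline{x}_n\equiv a\pmod q,\qquad 1\le x_i\le N,
$$
has at most $\left(N^{n/3}+N^{2n-1}/q\right)N^{o(1)}$ solutions.
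\end{corollary}

\section{High level outline of the argument}

Suppose that the variables in~\eqref{eq:main} are chosen one at a time, and let $D_j$ be the denominator of the $j$-th partial sum. Adding $1/x_j$ brings a new factor $y$ into the denominator and cancels an old factor $e$. By the divisor bound there are few possibilities for $e$, and the cancellation forces $y$ into a single residue class modulo $e$. So there are about $1+D_j/D_{j-1}$ choices for $x_j$. The exponent of $N$ that results is the total upward variation of the sequence $\log D_j/\log N$.

We are free to reorder the variables, and the order may depend on how their prime factors are shared. In Section~\ref{sec:count} we record this information in a weighted hypergraph on $\{1,\ldots,n\}$. The weight of a set $S$ measures the part common to exactly those $x_i$ with $i\in S$. Each vertex has degree at most $1$, and denominators correspond to cuts. An arbitrary order gives the exponent $n/2$.

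The gain comes from an archimedean observation. If all variables have size about $N$, then a non-zero subsum is $O(1/N)$, so its denominator is $\gg N$. Hence every cut has weight at least $1$. In particular, no pair has weight more than $1/2$. We show in Section~\ref{sec:order} that a random order then has upward variation at most $n/3$ on average. If no order does better, then all orders do equally well. Exchanging two consecutive vertices shows that this happens only for a triangle or a complete graph on four vertices. The latter is the case of Cayley's cubic, where we use Heath-Brown's theorem instead.

Finally, in Section~\ref{sec:blocks} we split a general solution into non-degenerate blocks. By Theorem~\ref{thm:U}, the main terms come from blocks of size two and three.

\section{Preliminaries}

\subsection{Notation}
Implied constants in $O$, $\ll$ and $\gg$ may depend on the number of variables, but on nothing else. The same applies to the terms $o(1)$, which refer to $N\to\infty$. We put $t_+=\max\{t,0\}$. The letter $p$ denotes a prime, $\ord_p$ is the $p$-adic order, and $\varphi$ and $\tau$ are the Euler function and the divisor function. We often use the bound $\tau(m)\le m^{o(1)}$.

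\subsection{Three and four variables}
Let $R(N)$ be the number of solutions to $1/a+1/b=1/c$ in positive integers up to $N$. Clearly
\begin{equation}\label{eq:U23}
U_2(N)=2N\qquad\text{and}\qquad U_3(N)=6R(N).
\end{equation}

\begin{lemma}\label{lem:three}
We have
$$
R(N)=\frac{6\log2}{\pi^2}N\log N+O(N).
$$
Moreover, for $n\in\{2,3\}$, equation~\eqref{eq:main} has at most $N^{o(1)}$ solutions with a prescribed value of one coordinate.
\end{lemma}

\begin{proof}
Write $a=gu$ and $b=gv$ with $\gcd(u,v)=1$. Then $c=guv/(u+v)$ is an integer exactly when $u+v$ divides $g$. Therefore
\begin{align*}
R(N)&=\sum_{\gcd(u,v)=1}\left\lfloor\frac{N}{(u+v)\max\{u,v\}}\right\rfloor\\
&=2N\sum_{u\le\sqrt N}\frac1u\sum_{\substack{v\le u\\ \gcd(u,v)=1}}\frac1{u+v}+O(N).
\end{align*}
By M\"obius inversion the inner sum is $(\varphi(u)/u)\log2+O(\tau(u)/u)$. The first claim now follows from
$$
\sum_{u\le\sqrt N}\frac{\varphi(u)}{u^2}=\frac3{\pi^2}\log N+O(1).
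$$
The second claim is trivial for $n=2$. For $n=3$ we write the equation as $(x_1+x_3)(x_2+x_3)=x_3^2$ and use the divisor bound.
\end{proof}

Heath-Brown~\cite{HB} proved that Cayley's cubic surface has $O(B(\log B)^6)$ rational points of height at most $B$ outside its nine lines, for $B\ge2$. Every point on these lines has a zero coordinate or two coordinates with sum zero, so non-degenerate solutions avoid them. Summing over $\gcd(x_1,\ldots,x_4)$, we obtain the next lemma.

\begin{lemma}\label{lem:HB}
We have $U_4(N)\ll N(\log N)^7$.
\end{lemma}

\section{Orderings of weighted hypergraphs}\label{sec:order}

\subsection{The cost of an ordering}
Let $V$ be a finite set. A \emph{weight} on $V$ is a family $w=(w_S)$ of non-negative reals, indexed by the subsets $S\subseteq V$ with $\#S\ge2$. We write $w_{uv}$ for $w_{\{u,v\}}$. A set $A\subseteq V$ \emph{splits} $S$ if $S$ meets both $A$ and $V\setminus A$. Put
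$$
d_v=\sum_{S\ni v}w_S\qquad\text{and}\qquad \kappa(A)=\sum_{S\text{ split by }A}w_S.
$$
For distinct $u,v\in V$ we have
\begin{equation}\label{eq:paircut}
\kappa(\{u,v\})=d_u+d_v-2w_{uv}-\sum_{S\supsetneq\{u,v\}}w_S.
\end{equation}

Fix a linear order on $V$. For $v\in S$, let $\epsilon_{v,S}$ be $1$ if $v$ is the first element of $S$, be $-1$ if it is the last element, and be $0$ otherwise. Define
$$
\Delta_v=\sum_{S\ni v}w_S\,\epsilon_{v,S}.
$$
The \emph{cost} of the order is $\sum_v(\Delta_v)_+$. Since $\sum_v\Delta_v=0$, the cost also equals $\frac12\sum_v|\Delta_v|$. Let $c(w)$ be the least cost of an order. It is a Lipschitz function of $w$. For unweighted graphs, minimising the cost is the balanced vertex-ordering problem of Biedl, Chan, Ganjali, Hajiaghayi and Wood~\cite{BCGHW}.

We call $w$ \emph{admissible} if
\begin{equation}\label{eq:adm}
d_v\le1\qquad\text{and}\qquad 2w_{uv}+\sum_{S\supsetneq\{u,v\}}w_S\le1
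\end{equation}
for all distinct $u,v\in V$. We call it \emph{strongly admissible} if in addition
\begin{equation}\label{eq:strong}
\kappa(A)\ge\min_{v\in A}d_v,\qquad \emptyset\ne A\subsetneq V.
\end{equation}

\begin{prop}\label{prop:order}
Let $\#V=n\ge2$.
\begin{enumerate}
\item[(i)] Every admissible weight satisfies $c(w)\le n/3$.
\item[(ii)] If $n\ge5$, there is $\theta_n<n/3$ such that every strongly admissible weight satisfies $c(w)\le\theta_n$.
\end{enumerate}
\end{prop}

If $\#S=3$, we can add $w_S/2$ to the weight of each of the three pairs in $S$ and then set $w_S=0$. This changes none of $d_v$, $\kappa(A)$, $\Delta_v$ or the left-hand sides in~\eqref{eq:adm}. So for the rest of this section we assume that
\begin{equation}\label{eq:notriples}
w_S=0\qquad\text{whenever }\#S=3.
\end{equation}
We say that $u$ is a \emph{neighbour} of $v$ if $w_{uv}>0$.

\subsection{Random orderings}
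Let $\E$ denote the average over all orders of $V$.

\begin{lemma}\label{lem:local}
Let $w$ be admissible and satisfy~\eqref{eq:notriples}. Then $\E|\Delta_v|\le2/3$ for every $v\in V$. If equality holds, then
$$
\sum_{u\ne v}w_{uv}=d_v=1,
$$
and either $w_{uv}=1/2$ for some $u$, or $v$ has exactly three neighbours.
\end{lemma}

\begin{proof}
We abbreviate $\epsilon_S=\epsilon_{v,S}$ and $\epsilon_u=\epsilon_{v,\{u,v\}}$. Let $v\in S$ and $\#S=s$. Then
\begin{equation}\label{eq:single}
\E|\epsilon_S|=2/s.
\end{equation}
Now let $u\notin S$. Since $\epsilon_u=\pm1$, we have $|\epsilon_u+\epsilon_S|=1+\epsilon_u\epsilon_S$. The product $\epsilon_u\epsilon_S$ equals $1$ exactly when $v$ is first or last in $S\cup\{u\}$, which has probability $2/(s+1)$. It equals $-1$ with probability $2/s-2/(s+1)$. Hence
\begin{equation}\label{eq:double}
\E|\epsilon_u+\epsilon_S|=1+\frac{2(s-1)}{s(s+1)}.
\end{equation}
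This is $4/3$ for $s=2$, and at most $13/10$ for $s\ge4$.

Put $W=\sum_{u\ne v}w_{uv}\le1$.

\medskip\noindent\textbf{Case A: $w_{uv}>W/2$ for some $u$.}
We add to $\Delta_v$ a dummy term of weight $1-d_v$ whose $\epsilon$ is identically zero, so that the total weight is $1$. The dummy term and the sets $S\ni v$ with $\#S\ge4$ and $u\notin S$ have total weight
$$
1-W-\sum_{S\supsetneq\{u,v\}}w_S\ge 2w_{uv}-W,
$$
by~\eqref{eq:adm}. We may therefore divide the term $w_{uv}\epsilon_u$ into two parts. A part of weight $W-w_{uv}$ is matched with the other pairs containing $v$. The rest, of weight $2w_{uv}-W>0$, is matched with an equal weight of the terms just described.

The unmatched terms have total weight $1-2w_{uv}$, and each of them is the dummy term or comes from a set with $\#S\ge4$. By~\eqref{eq:single} and~\eqref{eq:double},
$$
\E|\Delta_v|\le\frac43(W-w_{uv})+\frac{13}{10}(2w_{uv}-W)+\frac12(1-2w_{uv})
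<\frac12+\frac{w_{uv}}3\le\frac23.
$$

\medskip\noindent\textbf{Case B: $w_{uv}\le W/2$ for all $u$.}
If $W=0$, then $\E|\Delta_v|\le1/2$ by~\eqref{eq:single}. Otherwise divide a circle of length $W$ into arcs of lengths $w_{av}$, one for each neighbour $a$ of $v$. Let $m_{ab}$ be the measure of the set of points of the arc $a$ whose antipode lies in the arc $b$. Then
$$
m_{ab}=m_{ba},\qquad m_{aa}=0,\qquad \sum_bm_{ab}=w_{av}.
$$
Summing over unordered pairs of distinct neighbours, we get
\begin{equation}\label{eq:pairing}
\sum_aw_{av}\epsilon_a=\sum_{\{a,b\}}m_{ab}(\epsilon_a+\epsilon_b),
\qquad \sum_{\{a,b\}}m_{ab}=\frac W2.
\end{equation}
Thus
$$
\E|\Delta_v|\le\frac43\cdot\frac W2+\frac12(1-W)\le\frac23.
$$

Suppose that equality holds. Then we are in Case~B with $W=1$, so $\Delta_v$ is the sum in~\eqref{eq:pairing}, and the triangle inequality for this sum is an equality for every order. The pairs $\{a,b\}$ with $m_{ab}>0$ form a graph on the neighbours of $v$ without isolated vertices. It cannot contain two disjoint edges $\{a,b\}$ and $\{a',b'\}$. Indeed, an order with $a,b$ before $v$ and $a',b'$ after $v$ would give terms of opposite signs in~\eqref{eq:pairing}. So this graph is a triangle or a star. In the first case $v$ has three neighbours. In the second case the centre $u$ of the star satisfies $w_{uv}=\sum_bm_{ub}=1/2$.
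\end{proof}

\subsection{The extremal case: Proof of Proposition~\ref{prop:order}}
By Lemma~\ref{lem:local}, the average cost of an order is at most $n/3$. This proves~(i).

The strongly admissible weights form a compact set. So for~(ii) it suffices to show that each of them has $c(w)<n/3$. Suppose instead that $c(w)=n/3$. Then every order has cost exactly $n/3$, and equality holds in Lemma~\ref{lem:local} at every vertex. In particular, $w$ is supported on pairs and $d_v=1$ for all $v$. By~\eqref{eq:strong},
\begin{equation}\label{eq:cuts}
\kappa(A)\ge1,\qquad\emptyset\ne A\subsetneq V.
\end{equation}

Write $w(u,A)=\sum_{a\in A}w_{au}$. Let $u$ and $v$ be neighbours and let $A\subseteq V\setminus\{u,v\}$. Consider an order that begins with the elements of $A$, followed by $u$ and then $v$. In this order
$$
\Delta_u=1-2w(u,A),\qquad \Delta_v=1-2w(v,A)-2w_{uv}.
$$
Exchanging $u$ and $v$ affects no other vertex and preserves the cost. It follows that $F(w(u,A))=F(w(v,A))$, where
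$$
F(t)=(1-2t)_+-(1-2t-2w_{uv})_+.
$$
Since $w_{uv}>0$, we have $F(t)=0$ exactly when $t\ge1/2$. Hence, for all neighbours $u,v$ and all $A\subseteq V\setminus\{u,v\}$,
\begin{equation}\label{eq:swap}
w(u,A)\ge1/2\quad\Longleftrightarrow\quad w(v,A)\ge1/2.
\end{equation}

Assume first that $w_{uv}=1/2$ for some $u,v$, and let $z\ne v$ be another neighbour of $u$. Applying~\eqref{eq:swap} to $u,z$ with $A=\{v\}$ gives $w_{vz}\ge1/2$. Applying it to $v,z$ with $A=\{u\}$ then gives $w_{uz}\ge1/2$. All degrees are $1$, so $\kappa(\{u,v,z\})=0$. This contradicts~\eqref{eq:cuts}.

So all weights are less than $1/2$, and by Lemma~\ref{lem:local} every vertex has exactly three neighbours. Let $v,a,b$ be the neighbours of $u$. Then $w(u,\{a,b\})=1-w_{uv}>1/2$, so $w(v,\{a,b\})\ge1/2$ by~\eqref{eq:swap}. Hence both $a$ and $b$ are neighbours of $v$. By symmetry, any two of $u,v,a,b$ are neighbours, and so $\kappa(\{u,v,a,b\})=0$. As $n\ge5$, this again contradicts~\eqref{eq:cuts}. \qed

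\begin{remark}\label{rem:limit}
The weight that gives $1/(n-1)$ to every pair is strongly admissible for $n\ge3$, and every order has cost $\lfloor n^2/4\rfloor/(n-1)$. So part~(ii) fails for $n=4$, and no choice of order can bring the exponent in Theorem~\ref{thm:U} below $n/4$.
\end{remark}

\section{Counting along an ordering: Proofs of Theorems~\ref{thm:U} and~\ref{thm:inhom}}\label{sec:count}

\subsection{The weight attached to a solution}
We treat~\eqref{eq:main} as the case $\lambda=0$ of~\eqref{eq:inhom}. Let $x_0\ge1$ be the denominator of $\lambda$, so that $x_0=1$ if $\lambda=0$. We may assume that $x_0\le N^n$, as otherwise there are no solutions. Put
$$
V=\{1,\ldots,n\},\qquad V_0=V\cup\{0\},\qquad t_0=-\lambda,\qquad t_i=1/x_i\quad(i\in V).
$$
For $A\subseteq V_0$ let $s_A=\sum_{i\in A}t_i$. Then $s_A=-s_{V_0\setminus A}$.

We use the decomposition into relative greatest common divisors, a standard device in this subject; see, for example, \cite{BK,Els}. For a prime power $p^k$ with $k\ge1$, and for a non-empty set $S\subseteq V_0$, let
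$$
S(p^k)=\{i\in V_0:\ p^k\mid x_i\},\qquad z_S=\prod_{p^k:\ S(p^k)=S}p.
$$
Then $|x_i|=\prod_{S\ni i}z_S$. Define
$$
G_A=\prod_{S\text{ split by }A}z_S.
$$
For $\emptyset\ne A\subsetneq V_0$ we have
$$
\ord_pG_A=\min\Bigl\{\max_{i\in A}\ord_px_i,\ \max_{i\in V_0\setminus A}\ord_px_i\Bigr\}.
$$
Since $s_A$ and $s_{V_0\setminus A}$ have the same denominator, and $s_\emptyset=s_{V_0}=0$, it follows that
\begin{equation}\label{eq:integral}
G_As_A\in\Z,\qquad A\subseteq V_0.
\end{equation}
Taking $A=\{i\}$ shows that $x_i$ divides $G_{\{i\}}=|x_i|/z_{\{i\}}$. So $z_{\{i\}}=1$, and from now on we only consider sets with $\#S\ge2$. For these, $z_S\le N$.

Let $Z_S$ be the power of $2$ with $Z_S\le z_S<2Z_S$. The \emph{type} of the solution is the weight $w$ on $V_0$ defined by $Z_S=N^{w_S}$. There are at most $N^{o(1)}$ types, and every type satisfies
\begin{equation}\label{eq:degree}
d_v\le1,\qquad v\in V.
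\end{equation}
If $A\subseteq V$ and $s_A\ne0$, then~\eqref{eq:integral} gives
$$
1\le G_A|s_A|\le \frac{nG_A}{\min_{v\in A}|x_v|}.
$$
Since $G_A\ll N^{\kappa(A)}$ and $|x_v|\ge N^{d_v}$, we conclude that
\begin{equation}\label{eq:arch}
\kappa(A)\ge\min_{v\in A}d_v-O(1/\log N)\qquad\text{if }A\subseteq V\text{ and }s_A\ne0.
\end{equation}

\subsection{Solutions of a given type}
For a type $w$, let $w'$ be the weight on $V$ obtained by discarding the sets that contain $0$.

\begin{lemma}\label{lem:count}
Uniformly in $\lambda$ and $w$, equation~\eqref{eq:inhom} has at most $N^{c(w')+o(1)}$ solutions of type $w$.
\end{lemma}

\begin{proof}
After relabelling, we may assume that the order $1,\ldots,n$ has cost $c(w')$. Let $\Delta_1,\ldots,\Delta_n$ refer to this order and to $w'$. It suffices to show that, for given $x_1,\ldots,x_{j-1}$, at most $N^{(\Delta_j)_++o(1)}$ values of $x_j$ extend to a solution of type $w$.

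Consider such a solution. Let $A=\{0,\ldots,j-1\}$ and $G=G_A$, and put
$$
y=\prod_{\min S=j}z_S,\qquad
f=\prod_{\substack{S\ni j\\ \min S<j}}z_S,\qquad
e=\prod_{\max S=j}z_S.
$$
Then
$$
x_j=\pm fy,\qquad e\mid f,\qquad f\mid G,\qquad G\mid x_0x_1\cdots x_{j-1},\qquad G_{A\cup\{j\}}=Gy/e.
$$
By the divisor bound there are at most $N^{o(1)}$ choices for $e$, $f$, $G$ and the sign. We fix them. By~\eqref{eq:integral}, $h=Gs_A$ is an integer, and it is now also fixed. Since
$$
s_{A\cup\{j\}}=\frac hG\pm\frac1{fy}=\frac{hy\pm G/f}{Gy},
$$
a second application of~\eqref{eq:integral} gives
\begin{equation}\label{eq:cong}
hy\pm G/f\equiv0\pmod e.
\end{equation}

We claim that $\gcd(e,G/f)=1$. Let $p\mid e$, so that $\max S(p^k)=j$ for some $k$. Suppose that $S(p^\ell)$ is split by $A$. If $\ell\le k$, then $S(p^\ell)\supseteq S(p^k)$, so $j\in S(p^\ell)$. If $\ell>k$, then $S(p^\ell)\subseteq S(p^k)\subseteq A\cup\{j\}$, and again $j\in S(p^\ell)$ because $S(p^\ell)$ is not contained in $A$. Thus every factor $p$ of $G$ also occurs in $f$, which proves the claim.

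By the claim, \eqref{eq:cong} is soluble only if $\gcd(h,e)=1$. In that case it confines $y$ to one residue class modulo $e$. Moreover,
$$
y\ll Y:=\prod_{\min S=j}Z_S,\qquad
e\ge E:=\prod_{\substack{\max S=j\\ 0\notin S}}Z_S,
$$
and $Y/E=N^{\Delta_j}$. So there are $O(1+N^{\Delta_j})$ choices for $y$, as required.
\end{proof}

\subsection{Concluding the proofs}
We start with Theorem~\ref{thm:inhom}. Let $w$ be the type of a solution with $x_u+x_v\ne0$ for all $u\ne v$. Then~\eqref{eq:arch} applies to every pair $A=\{u,v\}\subseteq V$. Together with~\eqref{eq:paircut} and~\eqref{eq:degree}, it gives
$$
2w_{uv}+\sum_{S\supsetneq\{u,v\}}w_S\le\max\{d_u,d_v\}+O(1/\log N)\le1+O(1/\log N).
$$
Discarding sets does not increase the left-hand side. So $w'$ satisfies~\eqref{eq:adm} up to an error $O(1/\log N)$. All coordinates of $w'$ lie in $[0,1]$, so by compactness its distance from the set of admissible weights is $o(1)$, uniformly over the types that occur. Proposition~\ref{prop:order}(i) now gives $c(w')\le n/3+o(1)$. Applying Lemma~\ref{lem:count} and summing over the types proves Theorem~\ref{thm:inhom}.

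For $n=4$, Theorem~\ref{thm:U} follows from Lemma~\ref{lem:HB}. Let $n\ge5$ and $\lambda=0$. Then $x_0=1$, so $w_S=0$ whenever $0\in S$. Hence $w$ and $w'$ have the same degrees and cuts on $V$. For a non-degenerate solution, \eqref{eq:arch} holds for all $\emptyset\ne A\subsetneq V$. As above, $w'$ is therefore within $o(1)$ of a strongly admissible weight. Proposition~\ref{prop:order}(ii) and Lemma~\ref{lem:count} give
$$
U_n(N)\le N^{\theta_n+o(1)}
$$
with $\theta_n<n/3$, which proves Theorem~\ref{thm:U}. \qed

\section{Splitting into blocks: Proofs of Theorems~\ref{thm:I} and~\ref{thm:J}}\label{sec:blocks}

\subsection{Preparations}
A solution to~\eqref{eq:main} \emph{respects} a partition $\cP$ of $\{1,\ldots,n\}$ if its restriction to every block is a non-degenerate solution. By repeatedly removing a minimal vanishing subsum, we see that every solution respects some partition into blocks of size at least $2$. The number of solutions that respect $\cP$ is
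\begin{equation}\label{eq:product}
\prod_{B\in\cP}U_{\#B}(N).
\end{equation}
We regard a solution to~\eqref{eq:sym} as the solution $(x_1,\ldots,x_r,-y_1,\ldots,-y_r)$ to~\eqref{eq:main} with $n=2r$.

\begin{lemma}\label{lem:overlap}
Let $\cP\ne\cP'$ be partitions into blocks of size $2$ or $3$. Then at most $N^{\#\cP-1+o(1)}$ solutions respect both.
\end{lemma}

\begin{proof}
We may assume that such a solution exists. Take a block $B'\in\cP'\setminus\cP$. By non-degeneracy it is not contained in a block of $\cP$. Since $\#B'\le3$, some $B\in\cP$ meets $B'$ in exactly one index $i$. By~\eqref{eq:U23} and Lemma~\ref{lem:three}, the coordinates outside $B$ can be chosen in at most $N^{\#\cP-1+o(1)}$ ways. The equation for $B'$ then determines $x_i$, and Lemma~\ref{lem:three} leaves at most $N^{o(1)}$ choices for the other coordinates in $B$.
\end{proof}

\subsection{Irreducible solutions: Proof of Theorem~\ref{thm:I}}
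A partition respected by an irreducible solution has no block of size $2$. If it has a block of size at least $4$, then by~\eqref{eq:product}, Lemma~\ref{lem:three} and Theorem~\ref{thm:U} it is respected by $O(N^{2r/3-\delta})$ solutions, for some $\delta>0$. When $3\nmid r$ such a block must exist, and the upper bound follows.

For the lower bound, write $r=3k+2j$ with $k\ge0$ and $j\in\{1,2\}$. Then $2k+j=\lfloor2r/3\rfloor$. Consider the identities
$$
\frac1{2t}+\frac1{2t}=\frac1t,\qquad
\frac1t=\frac1{2t}+\frac1{2t},\qquad
\frac1{2t}+\frac1{12t}=\frac1{3t}+\frac1{4t}.
$$
Add $k$ copies of each of the first two and $j$ copies of the third, with independent parameters $t\le N/12$. This gives $\gg N^{2k+j}$ solutions to~\eqref{eq:sym}, of which only $O(N^{2k+j-1})$ fail to be irreducible.

Now let $r=3k$. It remains to consider partitions into $2k$ triples. Each triple contains variables from both sides of~\eqref{eq:sym}. So $k$ triples consist of two $x$'s and one $y$, and $k$ consist of one $x$ and two $y$'s. To form such a partition, we divide each side into $k$ pairs and $k$ single indices, and then match the pairs on each side with the single indices on the other. The number of these partitions is therefore
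$$
\left(\frac{(3k)!}{2^k\,k!\,k!}\right)^2(k!)^2=\left(\frac{(3k)!}{2^k\,k!}\right)^2.
$$
Each is respected by exactly $R(N)^{2k}$ solutions to~\eqref{eq:sym}.

If one of these solutions has $x_i=y_j$, then the two variables lie in different triples. By Lemma~\ref{lem:three}, this happens for at most $N^{2k-1+o(1)}$ solutions. By Lemma~\ref{lem:overlap}, the same bound holds for the solutions that are counted more than once. Hence
$$
I_{3k}(N)=\left(\frac{(3k)!}{2^k\,k!}\right)^2R(N)^{2k}+O\left(N^{2k-\delta}\right)
$$
for some $\delta>0$. Inserting the formula for $R(N)$ from Lemma~\ref{lem:three} completes the proof. \qed

\subsection{All solutions: Proof of Theorem~\ref{thm:J}}
Define the \emph{loss} of a block of size $m$ by
$$
\ell_2=0,\qquad \ell_3=\tfrac12,\qquad \ell_4=1,\qquad \ell_m=\tfrac m6+\delta_m\quad(m\ge5).
$$
By Lemmas~\ref{lem:three} and~\ref{lem:HB} and Theorem~\ref{thm:U}, we have $U_m(N)\le N^{m/2-\ell_m+o(1)}$. So a partition whose blocks have total loss $\ell$ is respected by at most $N^{n/2-\ell+o(1)}$ solutions.

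Let $n=2r$. A solution to~\eqref{eq:sym} respects a partition into pairs exactly when $(y_1,\ldots,y_r)$ is a permutation of $(x_1,\ldots,x_r)$. There are $r!N^r+O(N^{r-1})$ such solutions. The number of blocks of odd size is even, so every other partition has loss at least $1$. Equality holds only if, apart from pairs, the partition consists of one block of size $4$ or of two triples. By~\eqref{eq:product} and Lemmas~\ref{lem:three} and~\ref{lem:HB}, these partitions contribute $O(N^{r-1}(\log N)^7)$. This proves the upper bound for $J_r(N)-r!N^r$.

For the lower bound, take $1/a+1/b=1/c$ with $a,b\le N/2$ and $a\ne b$. By Lemma~\ref{lem:three} there are $\gg N\log N$ such triples. Put
$$
(x_1,x_2,y_1,y_2)=(a,b,2c,2c),\qquad x_i=y_i\quad(3\le i\le r).
$$
This gives $\gg N^{r-1}\log N$ solutions in which the $y_i$ are not a permutation of the $x_i$.

Finally, let $n=2r+1$. There are
$$
\frac{(2r+1)!}{6\cdot2^{r-1}(r-1)!}
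$$
partitions into one triple and $r-1$ pairs. By~\eqref{eq:U23}, each is respected by $6R(N)(2N)^{r-1}$ solutions. By Lemma~\ref{lem:overlap}, at most $N^{r-1+o(1)}$ solutions respect two of them. Every other partition has loss greater than $5/6$. Therefore
$$
T_{2r+1}(N)=\frac{(2r+1)!}{(r-1)!}N^{r-1}R(N)+O\left(N^{r-1/3}\right),
$$
and Lemma~\ref{lem:three} finishes the proof. \qed

\section{Sums of modular inverses: Proofs of Corollaries~\ref{cor:Kloost} and~\ref{cor:cong}}

\subsection{Moments of short Kloosterman sums}
By orthogonality, the moment in Corollary~\ref{cor:Kloost} is the number of solutions to
$$
\overline x_1+\cdots+\overline x_r\equiv\overline y_1+\cdots+\overline y_r\pmod q,\qquad 1\le x_i,y_i\le N.
$$
After multiplication by $x_1\cdots x_ry_1\cdots y_r$, this becomes a congruence between two integers in $[1,rN^{2r-1}]$. Since $q\ge rN^{2r-1}$, the congruence is equivalent to~\eqref{eq:sym}. The result now follows from Theorem~\ref{thm:J}. \qed

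\subsection{A lattice dichotomy}
We use a standard alternative from the geometry of numbers. It was applied to modular inverses by Bourgain and Garaev~\cite{BG}, and a version for modular square roots appears in~\cite[Section~6.1]{DKSZ}. Let
\begin{align*}
\Lambda&=\{(u,v)\in\Z^2:\ u\equiv av\pmod q\},\\
\mathcal B&=\{(u,v)\in\R^2:\ |u|\le nN^{n-1},\ |v|\le N^n\}.
\end{align*}
The lattice $\Lambda$ has determinant $q$. Each solution in Corollary~\ref{cor:cong} gives a point $(u,v)\in\Lambda\cap\mathcal B$, namely
$$
v=x_1\cdots x_n,\qquad u=v\left(\frac1{x_1}+\cdots+\frac1{x_n}\right).
$$

Suppose first that $\Lambda\cap\mathcal B$ lies on a line through the origin. Then $u/v$ is the same rational number for all solutions. The $x_i$ are positive, so by Theorem~\ref{thm:inhom} there are at most $N^{n/3+o(1)}$ solutions.

Otherwise the $M\ge3$ points of $\Lambda\cap\mathcal B$ are not collinear. By Pick's theorem their convex hull has area at least $(M-2)q/2$, and so $M\ll N^{2n-1}/q$. By the divisor bound, each value of $v$ comes from at most $N^{o(1)}$ solutions. This proves Corollary~\ref{cor:cong}. \qed

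\end{document}
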